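\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Om}{\Omega}
\newcommand{\lb}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ray}{\mathcal{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{deff}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}

\title{Optimal three-partitions of the ball for the sum of eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the optimal partition problem
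$$\min\Big\{\lb_1(\Om_1)+\lb_1(\Om_2)+\lb_1(\Om_3):\ \Om_i\subset B_1\ \hbox{open},\ \Om_i\cap\Om_j=\emptyset\Big\},$$
where $B_1$ is the unit ball of $\R^d$ and $\lb_1$ is the first Dirichlet eigenvalue. In the disc, and in every higher dimension, the only solution is the partition into three equal wedges. The same holds for the $p$-mean of the eigenvalues whenever $1\le p\le\infty$, and for all $p>0$ if $d\ge70$. The proof rests on a three-phase Poincar\'e inequality for the Gaussian measure, with an explicit quadratic correction for phases of unequal mass.
\end{abstract}

\textbf{Keywords:} optimal partitions, eigenvalues, triple junctions, Gaussian measure

\textbf{2020 Mathematics Subject Classification:} 49Q10, 35P15, 35R35, 49R05

\section{Introduction}

Fix $d\ge2$ and $p\in(0,\infty]$. We are concerned with the problem
\begin{equation}\label{pb}
\min\Big\{\Big(\frac13\sum_{i=1}^3\lb_1(\Om_i)^p\Big)^{1/p}:\ \Om_i\subset B_1\ \hbox{open and non-empty},\ \Om_i\cap\Om_j=\emptyset\Big\},
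\end{equation}
where for $p=\infty$ the cost is the largest of the three eigenvalues. The natural candidate is the \emph{Y-partition}, cut out of $B_1\subset\R^d$ by three half-hyperplanes which meet at equal angles along $\{x_1=x_2=0\}$. Its cells have eigenvalue $j_\nu^2$, where $\nu=(d+1)/2$ and $j_\nu$ is the first positive zero of the Bessel function $J_\nu$.

For $d=2$ and $p=\infty$, its optimality is the Mercedes star conjecture of Helffer and Hoffmann-Ostenhof \cite{HH}, recently proved by Sundqvist \cite{Su}. For finite $p$ the disc has been studied numerically \cite{BB}. The conjecture for all $d$ and $p$ is stated in the survey of Ognibene and Velichkov \cite[Section 2.3]{OV2}. The theorems for $p=\infty$ quoted there \cite{HHT,OV1} concern partitions of the sphere $\partial B_1$, for which the question goes back to Bishop \cite{Bi}. To our knowledge, no case of \eqref{pb} with $p<\infty$ has been settled, even in the disc.

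We prove (Theorem \ref{main}) that
\begin{itemize}
\item in every dimension, three disjoint open subsets of $B_1$ satisfy
$$\lb_1(\Om_1)+\lb_1(\Om_2)+\lb_1(\Om_3)\ge3j_\nu^2,$$
with equality only for the Y-partition, up to orthogonal maps and sets of zero capacity;
\item the Y-partition is the only solution of \eqref{pb} for every $p\in[1,\infty]$, and also for every positive $p\ge1-\eps_d$, where $\eps_d>0$ is explicit;
\item if $d\ge70$, then $\eps_d\ge1$, and the conjecture holds for all $p\in(0,\infty]$.
\end{itemize}
The range $0<p<1-\eps_d$, which occurs only for $d<70$, is left open.

Sundqvist transplants functions radially from the disc to the sphere and applies the min-max theorem of \cite{HHT}. Such a map changes the $L^2$ norms of the three phases by different factors. This is harmless for the maximum, but not for the sum. We use his construction with the Gaussian space as target, and we pay for the change of the norms with the following inequality (Theorem \ref{gauss}). If $v_1,v_2,v_3$ are non-negative, non-zero and have disjoint supports, then
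\begin{equation}\label{three}
\sum_{i=1}^3\|\nabla v_i\|^2\ge\frac32\sum_{i=1}^3\|v_i\|^2-8\sum_{i=1}^3\big(\|v_i\|-1\big)^2,
\end{equation}
where the norms are those of $L^2$ of the Gaussian measure. The transplantation saves at least $1/\beta$ times the square of the change of norm, and a classical identity of Rayleigh gives $1/\beta>8$ in every dimension (Lemma \ref{trans}, proved in the Appendix).

Inequality \eqref{three} is related to the treatment of three phases by Bucur and Velichkov \cite{BV}. They study each cell through its inner perturbations, and they obtain the gain in their three-phase monotonicity formula from an optimal three-partition, observing that an extremal pair of phases leaves no room for a third one. Remark \ref{room} is a Gaussian version of this observation, and inner perturbations also appear in Lemma \ref{first}. We measure the gain through the second variation (Sections \ref{s3} and \ref{s4}).

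Several ideas are borrowed. Translations and dilations are used as test functions in Gaussian partition problems in \cite{MR,MN,HT}, and the plan of integrating a differential inequality for the optimal values comes from \cite{MN}. The link between the stability of a partition and the spectrum on a double cover is studied in \cite{BCCKM}. Our nodal arguments follow \cite{Ch,HHOO}, and the level set computation in Lemma \ref{iso} is in the manner of \cite{Ta}.

\section{Preliminaries}

\subsection{The Gaussian space}

We write $\gamma$ for the standard Gaussian measure on $\R^d$ and for its density, $\|\cdot\|$ and $\ip\cdot\cdot$ for the norm and the scalar product of $L^2(\gamma)$, and
$$L=\Delta-x\cdot\nabla,\qquad\Ray(v)=\frac{\|\nabla v\|^2}{\|v\|^2}.$$
The embedding $H^1(\gamma)\subset L^2(\gamma)$ is compact, and multiplication by $|x|$ is bounded from $H^1(\gamma)$ to $L^2(\gamma)$. If $v$ has zero mean, then $\Ray(v)\ge1$, with equality only for linear functions.

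A triple $v=(v_1,v_2,v_3)$ in $H^1(\gamma)$ is \emph{segregated} if $v_i\ge0$ and $v_iv_j=0$ for $i\ne j$. It is \emph{admissible} if, in addition, no $v_i$ is identically zero. The model is the triple $Y$ of the restrictions of $|{\rm Re}\,(x_1+ix_2)^{3/2}|$ to the three components of its positivity set. It satisfies $\Ray(Y_i)=3/2$.

We shall use the Gaussian form of the two-phase inequality of \cite{FH}; see \cite{CK}.

\begin{teo}\label{fh}{\rm\bf(Friedland, Hayman; Beckner, Kenig, Pipher)}
If $v_1,v_2\in H^1(\gamma)$ are non-negative, non-zero and $v_1v_2=0$, then $\Ray(v_1)+\Ray(v_2)\ge2$.
\end{teo}

\begin{oss}\label{room}
Every admissible triple has $\max_i\Ray(v_i)>1$. Otherwise, choose $c>0$ such that $v_1-cv_2$ has zero mean. This function has quotient at most $1$, so it is linear, and then $v_3=0$.
\end{oss}

\subsection{Regularity theorems}

The next statement collects results of \cite[Section 8]{CTV} and \cite[Theorems 1.1 and 2.2, Sections 4 and 8]{TT}; for energy minimizers see also \cite{CL}.

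\begin{teo}\label{reg}{\rm\bf(Conti, Terracini, Verzini; Tavares, Terracini)}
Let $\phi=(\phi_1,\phi_2,\phi_3)\not\equiv0$ have non-negative components in $H^1_{loc}(\R^d)$, with $\phi_i\phi_j=0$ for $i\neq j$. Let $c_i\in C^\infty(\R^d)$, and suppose that the distributions $\mu_i=\Delta\phi_i+c_i\phi_i$ satisfy $0\le\mu_i\le\mu_j+\mu_k$ whenever $\{i,j,k\}=\{1,2,3\}$. Then the following hold.
\begin{enumerate}[(i)]
\item $\phi$ is locally Lipschitz, and $\Gamma=\{\phi=0\}$ has Hausdorff dimension at most $d-1$.
\item Set $H(x,r)=r^{1-d}\int_{\partial B_r(x)}|\phi|^2$ and $\mathcal N=\frac r2\partial_r\log H$. For small $r$, locally uniformly in $x$, $H$ is positive and $e^{Cr}(\mathcal N+1)$ is nondecreasing in $r$. On $\Gamma$ one has $\mathcal N(x,0^+)\ge1$.
\item The set $S=\{x\in\Gamma:\mathcal N(x,0^+)>1\}$ is closed, and locally finite if $d=2$. Near each point of $\Gamma\setminus S$, the set $\Gamma$ is a $C^{1,\alpha}$ hypersurface, and $|\nabla\phi|$ has the same non-zero limit from both sides.
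\end{enumerate}
\end{teo}

Given $\lb\in\R^3$, we say that a segregated triple $u\not\equiv0$ is \emph{$\lb$-extremal} if
\begin{equation}\label{extr}
0\le(L+\lb_i)u_i\le(L+\lb_j)u_j+(L+\lb_k)u_k\qquad\hbox{for }\{i,j,k\}=\{1,2,3\}.
\end{equation}
Theorem \ref{reg} then applies to $\phi=e^{-|x|^2/4}u$, with $c_i=\lb_i+d/2-|x|^2/4$. The open sets $\Om_i=\{u_i>0\}$ are the \emph{cells} of $u$.

\begin{lemma}\label{struct}
Let $u$ be $\lb$-extremal. Near a point of $\Gamma\setminus S$, the two sides of $\Gamma$ lie in different cells $\Om_i$, $\Om_j$, and $U=u_i-u_j$ solves $-LU=\lb_iU^+-\lb_jU^-$. In particular, $U\in W^{3,q}$ for every $q<\infty$, and $\nabla U\ne0$ on $\Gamma$. At every point of $S$, $|\nabla u|$ tends to zero.
\end{lemma}

\begin{proof}
If both sides were in $\Om_i$, then \eqref{extr} would give $(L+\lb_i)u_i=0$ near a zero of $u_i$, against the strong maximum principle. The equation for $U$ now follows from \eqref{extr}, and its right-hand side is Lipschitz.

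By Theorem \ref{reg} (ii), $e^{4Cr}H(y,r)/r^2$ is nondecreasing in $r$ for $y\in\Gamma$, and it tends to zero with $r$ if $y\in S$. Let $x\notin\Gamma$ be close to $x_0\in S$, let $y$ be a point of $\Gamma$ nearest to $x$, and let $s=|x-y|$. The interior gradient estimate in $B_s(x)$ gives, for every small $r\ge2s$,
$$|\nabla\phi(x)|^2\le Cs^{-d-2}\int_{B_{2s}(y)}|\phi|^2\le C\,\frac{H(y,r)}{r^2}.$$
We let first $x\to x_0$ and then $r\to0$.
\end{proof}

\begin{lemma}\label{hom}
Let $d=2$ and $1<\alpha\le3/2$. If $u$ is $(\alpha,\alpha,\alpha)$-extremal and $x\cdot\nabla u=\alpha u$, then $\alpha=3/2$ and $u=cY$, up to an orthogonal change of variables.
\end{lemma}

\begin{proof}
The set $S$ is locally finite and invariant under dilations, so $S\subset\{0\}$. The functions $u_i$ in their cells, and the functions $U$ of Lemma \ref{struct}, are harmonic and $\alpha$-homogeneous. Hence, in polar coordinates, $u_1+u_2+u_3=cr^\alpha|\cos(\alpha\vartheta+\vartheta_0)|$, and $2\alpha$ is an integer. Thus $\alpha=3/2$. By Lemma \ref{struct}, the three sectors belong to different cells.
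\end{proof}

We also need the following planar result \cite{HW}, which includes unique continuation.

\begin{teo}\label{hw}{\rm\bf(Hartman, Wintner)}
Let $f\not\equiv0$ be a weak solution of $\Delta f+b\cdot\nabla f+cf=0$ in a domain of $\C$ containing $0$, with $b$ and $c$ locally bounded, and let $f(0)=0$. Then there are an integer $k\ge1$ and $c_0\in\C\setminus\{0\}$ such that
$$f={\rm Re}(c_0\zeta^k)+o(|\zeta|^k),\qquad2\partial_\zeta f=kc_0\zeta^{k-1}+o(|\zeta|^{k-1})\qquad\hbox{as }\zeta\to0.$$
\end{teo}

\subsection{Radial transplantation}

Let $N=2\nu+2=d+3$, and let $j_\nu=j_{\nu,1}<j_{\nu,2}<\dots$ be the positive zeros of $J_\nu$. Rayleigh's identities \cite[Chapter 15]{Wa} read
\begin{equation}\label{ray}
\sum_kj_{\nu,k}^{-2}=\frac1{2N},\qquad\sum_kj_{\nu,k}^{-4}=\frac1{2N^2(N+2)}.
\end{equation}
The second one shows that
\begin{equation}\label{beta}
\beta:=\frac{N^2(N+2)}{4j_\nu^4}<\frac18.
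\end{equation}

Let $B$ be the ball of radius $j_\nu$ centred at the origin. As in \cite{Su}, we match the weights of the angular energies. We define increasing bijections $\rho:(0,1)\to(0,j_\nu)$ and $r:(0,1)\to(0,\infty)$ of a variable $t$ by
$$dt=c_1J_\nu(\rho)^2\,\frac{d\rho}\rho=c_2\,r^de^{-r^2/2}\,dr,$$
where $c_1,c_2$ are normalizing constants. For a function $u$ on $B$, we define $w$ on $(0,1)\times\partial B_1$ and $\T u$ on $\R^d$ by
\begin{equation}\label{defT}
u(\rho\omega)=\sqrt{c_1}\,\rho^{1-d/2}J_\nu(\rho)\,w(t,\omega),\qquad\T u(r\omega)=\sqrt{c_2}\,(2\pi)^{d/4}r^{3/2}\,w(t,\omega).
\end{equation}
The map $\T$ is injective and preserves signs and disjointness of supports. It sends the first eigenfunctions of the Y-partition of $B$ to multiples of the $Y_i$.

\begin{lemma}[Transplantation lemma]\label{trans}
The map $\T$ is bounded from $H^1_0(B)$ to $H^1(\gamma)$. There is a constant $0<\theta\le\frac2N+\frac N{j_\nu^2}$ such that, for every $u\in H^1_0(B)$,
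\begin{equation}\label{transineq}
\int_B\big(|\nabla u|^2-u^2\big)\,dx\ge\|\nabla\T u\|^2-\frac32\|\T u\|^2+\frac1\beta\Big(\|\T u\|-\sqrt\theta\,\|u\|_{L^2(B)}\Big)^2.
\end{equation}
\end{lemma}

Its proof is independent of the next three sections and is given in the Appendix.

\section{Optimal triples for the Gaussian energy}\label{s3}

We say that an admissible triple $v$ \emph{realizes} $\lb\in\R^3$ if $\Ray(v_i)\le\lb_i$ for each $i$, and we denote by $\K=\K_d$ the set of realized points. It is closed, by the compactness of the embedding, and it is stable under increasing any coordinate. It contains $P=\frac32\one$, where $\one=(1,1,1)$. We do not know that $\K$ is convex, so we touch it with curved surfaces.

\begin{deff}
A point $\lb\in\K$ is exposed, with weights $m_i\ge0$, $m_1+m_2+m_3=1$, if there is $C>0$ such that
\begin{equation}\label{exp}
m\cdot(\lb'-\lb)\ge-C|\lb'-\lb|^2\qquad\hbox{for every $\lb'\in\K$ close to $\lb$.}
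\end{equation}
\end{deff}

\begin{oss}\label{touch}
Suppose that $F$ attains its minimum over $\K$ at $\lb$, that $F$ is $C^2$ near $\lb$, and that $\nabla F(\lb)\ne0$. Then $\partial_iF(\lb)\ge0$, and $\lb$ is exposed with weights proportional to $\nabla F(\lb)$.
\end{oss}

In the rest of this section $\lb$ is exposed with weights $m$, the triple $v$ realizes $\lb$, and
$$\|v_i\|=1,\qquad u_i=\sqrt{m_i}\,v_i.$$
For positive weights, the competitors in the next proof are those of \cite{CTV}.

\begin{lemma}\label{first}
For each $i$ we have $m_i>0$ and $\Ray(v_i)=\lb_i$. The triple $u$ is $\lb$-extremal.
\end{lemma}

\begin{proof}
We begin with inner perturbations. Let $\lb_i^*\le\lb_i$ be the minimum of $\Ray$ among the functions which vanish a.e. on $\{v_i=0\}$. Lowering $\lb_i$ towards $\lb_i^*$ keeps the point in $\K$. So, if $m_i>0$, then \eqref{exp} forces $\lb_i^*=\lb_i$, and $v_i$ is a minimizer. If $m_i=0$, we replace $v_i$ by a non-negative normalized minimizer. Set
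$$q_i(f,g)=\ip{\nabla f}{\nabla g}-\lb_i^*\ip fg,\qquad q_i(f)=q_i(f,f),\qquad\mu_i(\varphi)=-q_i(v_i,\varphi).$$
Let $0\le\varphi\in C_c^\infty(\R^d)$ and $g=\min\{v_i,t\varphi\}$. Then $q_i(v_i,g)=0$, that is,
$$\int_{\{v_i<t\varphi\}}|\nabla v_i|^2d\gamma=-t\int_{\{v_i\ge t\varphi\}}\nabla v_i\cdot\nabla\varphi\,d\gamma+\lb_i^*\ip{v_i}g.$$
By dominated convergence, $\|\nabla g\|^2=t\mu_i(\varphi)+o(t)$ as $t\to0^+$. In particular, $\mu_i\ge0$.

Now fix $c_2,c_3>0$, put $g_j=\min\{v_j,t\varphi/c_j\}$ for $j=2,3$, and consider the admissible triple
$$\tilde v_1=v_1+t\varphi-c_2g_2-c_3g_3,\qquad\tilde v_2=v_2-g_2,\qquad\tilde v_3=v_3-g_3.$$
We have $\|\tilde v_i\|=1+O(t)$. Since $v_1,g_2,g_3$ have disjoint supports,
$$q_1(\tilde v_1)=t\big(-2\mu_1+c_2\mu_2+c_3\mu_3\big)(\varphi)+o(t),\qquad q_j(\tilde v_j)=q_j(g_j)=\frac t{c_j}\mu_j(\varphi)+o(t).$$
We apply \eqref{exp} with $\lb_i'=\lb_i+\Ray(\tilde v_i)-\lb_i^*$ and find
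$$2m_1\mu_1(\varphi)\le\sum_{j=2,3}\Big(m_1c_j+\frac{m_j}{c_j}\Big)\mu_j(\varphi).$$
Taking the infimum in $c_2,c_3$ gives $\sqrt{m_1}\mu_1\le\sqrt{m_2}\mu_2+\sqrt{m_3}\mu_3$, which is trivially true also when $m_1=0$. Permuting the indices, we obtain \eqref{extr}. By Theorem \ref{reg}, the set $\{u=0\}$ has zero measure. If $m_i$ were zero, this set would contain $\{v_i>0\}$. So all the weights are positive.
\end{proof}

By Lemma \ref{struct}, near each point of $M=\R^d\setminus S$ there are exactly two $C^1$ functions with modulus $u_1+u_2+u_3$, and they are opposite. Their germs form a two-sheeted cover $\widetilde M\to M$, possibly disconnected. On $\widetilde M$ they define a single function $U$, which is \emph{odd}, in the sense that it changes sign when the sheets are exchanged. It solves
$$-LU=VU,\qquad\hbox{where }V=\lb_i\hbox{ on }\Om_i.$$
The product of two odd functions is a function on $M$, and norms and scalar products of odd functions are computed on $M$. Thus $\|U\|=1$.

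Let $\X$ be the completion of the odd functions of $C_c^\infty(\widetilde M)$ in the norm $(\|f\|^2+\|\nabla f\|^2)^{1/2}$, and set
$$Q(f,g)=\ip{\nabla f}{\nabla g}-\ip{Vf}g,\qquad Q(f)=Q(f,f).$$
By density, for $f,g\in\X$ we have $|f|\in H^1(\gamma)$, $|x|f\in L^2(\gamma)$ and
\begin{equation}\label{ibp}
\ip{\partial_kf}g=\ip f{x_kg-\partial_kg}.
\end{equation}

\begin{lemma}\label{member}
Let $f\in C^1(\widetilde M)$ be odd and tend to zero at every point of $S$. If $f$ and $Lf$ belong to $L^2(\gamma)$, then $f\in\X$ and $\ip{\nabla f}{\nabla g}=-\ip{Lf}g$ for all $g\in\X$. Moreover, $1_Af\in\X$ for every union $A$ of components of $\{f\ne0\}\subset M$.
\end{lemma}

\begin{proof}
Let $f_\delta={\rm sign}(f)(|f|-\delta)^+$ and $\eta\in C_c^\infty(\R^d)$, with $|\eta|\le1$ and $|\nabla\eta|\le1$. The Lipschitz function $\eta^2f_\delta$ has compact support in $\widetilde M$. Testing $Lf$ with it gives
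$$\|\eta\nabla f_\delta\|^2\le\|Lf\|\,\|f\|+2\|f\|\,\|\eta\nabla f_\delta\|.$$
Hence $\nabla f\in L^2(\gamma)$. As $\delta\to0$ and $\eta\to1$, the functions $\eta f_\delta$ and $\eta1_Af_\delta$ converge to $f$ and $1_Af$ in the norm of $\X$. The identity follows by density.
\end{proof}

\begin{lemma}\label{jacobi}
The functions $U$, $\partial_kU$, $A_k=x_kU-\partial_kU$ and $x\cdot\nabla U$ belong to $\X$. For all $g\in\X$ we have $Q(U,g)=0$ and
$$Q(\partial_kU,g)=-\ip{\partial_kU}g,\qquad Q(A_k,g)=\ip{A_k}g,\qquad Q(x\cdot\nabla U,g)=-2\ip{\Delta U}g.$$
\end{lemma}

\begin{proof}
The function $VU$ is locally Lipschitz, with gradient $V\nabla U$. Differentiating the equation of $U$, we find
$$(L+V)\partial_kU=\partial_kU,\qquad(L+V)A_k=-A_k,\qquad(L+V)(x\cdot\nabla U)=2\Delta U,$$
where $\Delta U=x\cdot\nabla U-VU$. All these functions tend to zero at $S$, by Lemma \ref{struct}. We apply Lemma \ref{member} first to $U$ and $\partial_kU$. This gives $|x|U,\,|x||\nabla U|\in L^2(\gamma)$, and so it applies to the other two functions.
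\end{proof}

\begin{lemma}\label{index}
There is no three-dimensional subspace of $\X$ on which $Q$ is negative definite.
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty(\widetilde M)$ be odd. For small $|t|$ we split $|U+tf|$ into an admissible triple $u^t$. Near the interface between $\Om_i$ and $\Om_j$, on the sheet where $U=u_i-u_j$, we set $u_i^t=(U+tf)^+$ and $u_j^t=(U+tf)^-$. Elsewhere $U+tf$ has the sign of $U$, and we set $u_i^t=1_{\Om_i}|U+tf|$. Since $\nabla U\ne0$ on $\Gamma\setminus S$, differentiation at $t=0$ gives
$$q_i(u_i^t)=t\,\ell_i(f)+o(t),\qquad\ell_i(f)=-\int_{\partial\Om_i}|\nabla U|\,f\,\gamma\,d\HH^{d-1},$$
where $f$ is evaluated on the sheet on which $U=u_i$ in $\Om_i$. Each interface is counted twice, with opposite signs, so $\ell_1+\ell_2+\ell_3=0$. The points which change cell form a set of measure $O(t)$, and $U+tf=O(t)$ there. Therefore
$$\sum_iq_i(u_i^t)=Q(U+tf)+O(t^3)=t^2Q(f)+O(t^3).$$

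Suppose that $\ell_1(f)=\ell_2(f)=0$. Since $\|u_i^t\|^2=m_i+O(t)$, we have $\Ray(u_i^t)-\lb_i=o(t)$ and
$$\sum_im_i\big(\Ray(u_i^t)-\lb_i\big)=t^2Q(f)+o(t^2).$$
By \eqref{exp}, $Q(f)\ge0$. So $Q\ge0$ on a subspace of test functions of codimension at most two, and the claim follows by density.
\end{proof}

\begin{prop}\label{plane}
After a rotation, $u$ depends only on $(x_1,x_2)$, and $\lb$ is an exposed point of $\K_2$ with the same weights. If $d=2$, the space $E={\rm span}\{\partial_1U,\partial_2U\}$ has dimension two, and
\begin{equation}\label{pos}
Q(g)\ge0\qquad\hbox{for every $g\in\X$ orthogonal to $E$ in $L^2(\gamma)$.}
\end{equation}
\end{prop}

\begin{proof}
On the span of $\partial_1U,\dots,\partial_dU$ we have $Q=-\|\cdot\|^2$. By Lemma \ref{index} this span has dimension at most two, so $u$ is constant in $d-2$ directions. As $\K_2\subset\K_d$, the first claim follows.

Let $d=2$, and suppose that $u$ depends only on $x_1$. Then $S$ is locally finite and invariant under translations in $x_2$, hence empty. So $U$ can be viewed as a function on $\R$, with at least two zeros, all simple. Its derivative $U'$ is then a sign-changing eigenfunction of $-L-V$ on the line, with eigenvalue $-1$. Consequently the ground state $f_0$ of this operator has eigenvalue $\mu<-1$. The functions $f_0$, $U'$ and $x_2f_0$ are orthogonal eigenfunctions in the plane, with the negative eigenvalues $\mu$, $-1$ and $\mu+1$. This contradicts Lemma \ref{index}, so $\dim E=2$.

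Finally, a function orthogonal to $E$ is also $Q$-orthogonal to $E$. Thus \eqref{pos} follows from Lemma \ref{index}.
\end{proof}

\section{Interaction between the three cells}\label{s4}

Up to Proposition \ref{key} we keep the notation of Section \ref{s3} and take $d=2$. By \eqref{pos}, the derivatives of $U$ are ground states of $Q$. We first deduce that the cells have a single junction.

\begin{lemma}\label{conn}
Each cell is connected. For every $f\in E\setminus\{0\}$, the subsets $\{f>0\}$ and $\{f<0\}$ of $\widetilde M$ are connected.
\end{lemma}

\begin{proof}
Suppose that $\{U\ne0\}\subset M$ has four distinct components $D_1,\dots,D_4$. Some non-zero combination $g$ of $1_{D_1}U$, $1_{D_2}U$, $1_{D_3}U$ is orthogonal to $E$, and $Q(g)=0$. By \eqref{pos}, $Q(g,\cdot)=0$. So $g$ solves $(L+V)g=0$ and vanishes on $D_4$. Since $M$ is connected, this contradicts unique continuation.

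Let $D$ be a component of $\{f\ne0\}\subset M$ and $g=1_Df$. Then $Q(g)=Q(f,g)=-\|g\|^2$, and \eqref{pos} gives $g\in E$. By unique continuation there is no other component. Both $\{f>0\}$ and $\{f<0\}$ project homeomorphically onto $D$.
\end{proof}

We call $x_0\in S$ a \emph{branch point} if the cover is non-trivial around $x_0$. Filling in the punctures of $\widetilde M$, we get a Riemann surface $\widehat M$, with a holomorphic involution $\iota$ exchanging the sheets. Over a branch point we use the coordinate $\zeta$ given by $x_1+ix_2=x_0+\zeta^2$. We extend $U$ and the functions of $E$ by zero to the added points. In holomorphic coordinates they are continuous, have locally finite Dirichlet integral, and solve equations as in Theorem \ref{hw} away from these points. Points have zero capacity, so the equations hold everywhere, and the functions are $C^1$ on $\widehat M$.

\begin{prop}\label{junction}
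The set $S$ consists of a single branch point $x_0$. The map $\Psi=(\partial_1U,\partial_2U)$ vanishes on $\widehat M$ only over $x_0$. Every $f\in E\setminus\{0\}$ has non-zero differential at each of its zeros in $\widehat M$.
\end{prop}

\begin{proof}
\emph{Step 1. $\widehat M$ is a planar domain.} At a branch point $U$ is odd in $\zeta$, so its order $k$ in Theorem \ref{hw} is odd, and
\begin{equation}\label{expansion}
\partial_1U-i\partial_2U=\tfrac k2\,c_0\,\zeta^{k-2}+o(|\zeta|^{k-2}).
\end{equation}
By Lemma \ref{struct}, $k\ge3$. In the plane the point is surrounded by $k$ nodal sectors, and adjacent sectors belong to different cells. As $k$ is odd, the point is the end of a segment in each of the three cells. If there were three branch points, we could join them by a tripod inside each connected cell, and obtain a planar drawing of the graph $K_{3,3}$. So there are at most two.

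If there were none, $\widehat M$ would consist of two planes. By Lemma \ref{conn}, no function of $E$ would change sign on a sheet. But $\dim E=2$, so $E$ contains a non-zero function with zero mean on a sheet. Hence there are one or two branch points, and we may identify $\widehat M$ conformally with $\C$ or $\C\setminus\{0\}$.

\emph{Step 2. The zeros of $f\in E\setminus\{0\}$ are simple.} From a zero of order at least two there issue four short segments on which the sign of $f$ alternates. Joining the two positive ones inside $\{f>0\}$, we get a Jordan curve which separates the two negative ones. This contradicts Lemma \ref{conn}. In particular, $D\Psi$ is invertible at every zero $z$ of $\Psi$. We write ${\rm ind}(z)$ for the sign of its determinant.

\emph{Step 3. Two distinct zeros $z,z'$ of $\Psi$ have opposite indices.} Let $f_\vartheta=\cos\vartheta\,\partial_1U+\sin\vartheta\,\partial_2U$. For a small fixed $\delta>0$, the points
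$$z_\vartheta=z+\delta\nabla_\zeta f_\vartheta(z),\qquad z'_\vartheta=z'+\delta\nabla_\zeta f_\vartheta(z')$$
lie in $\{f_\vartheta>0\}$ for all $\vartheta$; here $\zeta$ is the global coordinate. The set $\{f_\vartheta<0\}\cup\{z,z'\}$ is connected. So the form $\alpha=d\arg\frac{\zeta-z}{\zeta-z'}$ has no periods in $\{f_\vartheta>0\}$, and its integral $\tau(\vartheta)$ along a path from $z'_\vartheta$ to $z_\vartheta$ in this set is well defined and $2\pi$-periodic. A given path stays in $\{f_\vartheta>0\}$ when $\vartheta$ varies slightly, hence $\frac{d\tau}{d\vartheta}=\alpha(\partial_\vartheta z_\vartheta)-\alpha(\partial_\vartheta z'_\vartheta)$. Integrating over a period, we get $0=2\pi({\rm ind}(z)+{\rm ind}(z'))$.

\emph{Step 4. Conclusion.} Since $\Psi\circ\iota=-\Psi$ and $\iota$ preserves the orientation, the zeros $z$ and $\iota(z)$ have the same index. By Step 3 they coincide, so every zero lies over a branch point. There $k=3$ by Step 2, and \eqref{expansion} gives ${\rm ind}(z)=-1$. By Step 3 again, $\Psi$ has only one zero. It remains to recall that $\Psi$ vanishes over every point of $S$.
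\end{proof}

The next lemma turns this topological information into an estimate, which is an equality for $Y$.

\begin{lemma}\label{iso}
We have $\displaystyle2\Big|\int\det D^2U\,d\gamma\Big|\le\|\partial_1U\|\,\|\partial_2U\|$.
\end{lemma}

\begin{proof}
Let $f_k=\partial_kU/\|\partial_kU\|$, let $\chi$ be a local argument of $f_1+if_2$, and set
$$\varrho=\gamma\,(f_1^2+f_2^2),\qquad J=\gamma\,(f_1\nabla f_2-f_2\nabla f_1)=\varrho\,\nabla\chi.$$
The field $J$ is continuous on $\R^2\setminus\{x_0\}$. It does not vanish there, because $J(x)/\gamma(x)$ is the gradient at $x$ of the function $f_1(x)f_2-f_2(x)f_1\in E\setminus\{0\}$, which is zero at $x$. It is bounded near $x_0$, where $f_k=O(|\zeta|)$ and $\nabla f_k=O(|\zeta|^{-1})$. Since $f_1$ and $f_2$ solve the same equation, ${\rm div}\,J=0$ away from $x_0$, hence in $\R^2$. Thus $J=(\partial_2G,-\partial_1G)$ for a locally Lipschitz function $G$. We have $(1+|x|)|\nabla G|\in L^1(\R^2)$, and by the Sobolev inequality we may choose the additive constant so that $G\in L^2(\R^2)$.

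By the co-area formula, for a.e. $s$ the level set $C_s=\{G=s\}$ is a closed one-dimensional $C^1$ submanifold of finite length, which avoids $x_0$. Its components are therefore Jordan curves. Each of them encloses a local extremum of $G$, which can only be $x_0$. Two such curves would enclose another extremum between them. So $C_s$ is empty, or it is a single Jordan curve around $x_0$. Let $O_s=\{G>s\}$ for $s>0$ and $O_s=\{G<s\}$ for $s<0$. This set has finite area, so it is empty or it is the interior of $C_s$.

The map $(f_1,f_2)$ has a single zero on $\widehat M$, and this zero is non-degenerate. Hence $\chi$ varies by $\pm2\pi$ along the lift of $C_s$, and by $\pm\pi$ along $C_s$. As $\nabla\chi$ is tangent to $C_s$ and never zero, $\int_{C_s}|\nabla\chi|\,d\HH^1=\pi$. The isoperimetric and Cauchy--Schwarz inequalities give
$$4\pi|O_s|\le\HH^1(C_s)^2\le\pi\int_{C_s}\frac{d\HH^1}{|\nabla\chi|}=\pi\int_{C_s}\frac\varrho{|\nabla G|}\,d\HH^1.$$
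Integrating in $s$, we find $4\int|G|\,dx\le\int\varrho\,dx=2$. Finally,
$$2\int\det(\nabla f_1,\nabla f_2)\,d\gamma=\int(x_1J_2-x_2J_1)\,dx=-\int x\cdot\nabla G\,dx=2\int G\,dx.$$
The first equality is an integration by parts for odd test functions, and both of its sides are continuous on $\X\times\X$. The last term has modulus at most one, which is the claim.
\end{proof}

\begin{prop}\label{key}
Let $\bar\lb=\sum_im_i\lb_i$ and $\sigma^2=\sum_im_i(\lb_i-\bar\lb)^2$. Then
\begin{equation}\label{key1}
\sum_i\|x\cdot\nabla u_i-\lb_iu_i\|^2\le\sigma^2.
\end{equation}
If moreover $\bar\lb\ge7/6$, then
\begin{equation}\label{key2}
\sigma^2\le\frac{152}{21}\Big(\frac32-\bar\lb\Big).
\end{equation}
\end{prop}

\begin{proof}
Rotate the axes so that $\ip{\partial_1U}{\partial_2U}=0$ and $a_1\le a_2$, where $a_k=\|\partial_kU\|^2$. Then $a_1>0$ and $a_1+a_2=\bar\lb$.

\emph{Step 1. Dilations.} The functions
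$$W=(V-\bar\lb)U,\qquad\psi=x\cdot\nabla U-\bar\lb U$$
belong to $\X$ and satisfy $\|W\|=\sigma$, $Q(W)=0$ and $\Delta U=\psi-W$. By Lemma \ref{jacobi},
\begin{equation}\label{dil}
Q(\psi,g)+2\ip\psi g=2\ip Wg\qquad\hbox{for all }g\in\X.
\end{equation}
Set $\delta=Q(\psi)+\|\psi\|^2$, which is non-negative by \eqref{pos}. Taking $g=\psi$, we get
\begin{equation}\label{delta}
\|\Delta U\|^2=\sigma^2-\delta.
\end{equation}
Since $\Delta U=x\cdot\nabla U-VU$, this proves \eqref{key1}.

\emph{Step 2. An upper bound for $\delta$.} By Lemma \ref{jacobi},
$$\|D^2U\|^2=\int(V-1)|\nabla U|^2d\gamma=\sum_im_i\lb_i(\lb_i-1)=\sigma^2+\bar\lb(\bar\lb-1).$$
As $(\Delta U)^2=|D^2U|^2+2\det D^2U$, we deduce from \eqref{delta} and Lemma \ref{iso} that
\begin{equation}\label{upper}
\delta\le\sqrt{a_1a_2}-\bar\lb(\bar\lb-1).
\end{equation}

\emph{Step 3. A lower bound for $\delta$.} The functions $\partial_kU$ and $A_l$ are orthogonal, since they have different eigenvalues. From \eqref{ibp} we get
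$$\ip{A_1}{A_2}=0,\qquad\|A_k\|^2=1+a_k,\qquad\ip W{A_k}=\ip W{\partial_kU}=:w_k.$$
Let $W'$ and $\psi'$ be the components of $W$ and $\psi$ orthogonal to $\partial_1U,\partial_2U,A_1,A_2$, and set
$$\eta_-=\sum_k\frac{w_k^2}{a_k},\qquad\eta_+=\sum_k\frac{w_k^2}{1+a_k},\qquad\eta'=\|W'\|^2.$$
Then $\eta_-\le(1+1/a_1)\eta_+$. The identities $\|W\|=\sigma$ and $Q(W)=0$ give
\begin{equation}\label{eta}
\sigma^2=\eta_-+\eta_++\eta'\le\Big(2+\frac1{a_1}\Big)\eta_++\eta',\qquad Q(W')=\eta_--\eta_+\le\frac{\eta_+}{a_1}.
\end{equation}
By \eqref{dil}, $\ip\psi{A_k}=\frac23w_k$ and $Q(\psi',W')+2\ip{\psi'}{W'}=2\eta'$. By \eqref{pos}, for every real $\tau$ we have $Q(\psi'-\tau W')+\|\psi'-2\tau W'\|^2\ge0$. Expanding this inequality, we obtain
$$\delta=\frac89\eta_++Q(\psi')+\|\psi'\|^2\ge\Big(\frac89-\frac{\tau^2}{a_1}\Big)\eta_++4\tau(1-\tau)\eta'.$$
We choose $\tau=\frac{a_1}{4(2a_1+1)}$. Then $\tau\le\frac18$ and $\tau^2/a_1\le\frac1{128}<\frac89-\frac78$, and \eqref{eta} yields
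\begin{equation}\label{lower}
\frac78\,\sigma^2\le\Big(2+\frac1{a_1}\Big)\delta.
\end{equation}

\emph{Step 4. Conclusion.} Write $\ell=\bar\lb-1\ge\frac16$, $I=\frac32-\bar\lb=\frac12-\ell$ and $q=\sqrt{a_2/a_1}$. From \eqref{upper} we get
$$\delta\le\bar\lb I,\qquad\frac\delta{a_1}\le q-\ell(1+q^2)\le\frac1{4\ell}-\ell=\Big(1+\frac1{2\ell}\Big)I.$$
In particular $I\ge0$, so $\frac13\le2\ell\le1$. Now \eqref{lower} gives $\frac78\sigma^2\le(3+2\ell+\frac1{2\ell})I\le\frac{19}3I$.
\end{proof}

We return to an arbitrary dimension $d\ge2$. By Proposition \ref{plane}, inequality \eqref{key2} applies to the exposed points of $\K_d$.

\begin{lemma}\label{compact}
Let $\lb^n$ be exposed points with weights $m^n$, and suppose that $\lb^n\to\alpha\one$ with $\alpha\le3/2$. Then $\alpha=3/2$ and $m^n\to\frac13\one$.
\end{lemma}

\begin{proof}
Since $\K$ is closed, $\alpha>1$ by Remark \ref{room}. The associated planar triples $u^n$ are bounded in $H^1(\gamma)$. Let $u$ be the limit of a subsequence, weakly in $H^1(\gamma)$ and strongly in $L^2(\gamma)$. Then $\sum_i\|u_i\|^2=1$ and $u$ is $\alpha\one$-extremal. By \eqref{key1}, $x\cdot\nabla u=\alpha u$. Lemma \ref{hom} gives $\alpha=3/2$ and $\|u_i\|^2=1/3$.
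\end{proof}

\begin{teo}[Three-phase inequality]\label{gauss}
Let $h(t)=8t/(8+t)$. Every admissible triple $v$ satisfies
\begin{equation}\label{gaussineq}
\sum_{i=1}^3h\Big(\Ray(v_i)-\frac32\Big)\ge0.
\end{equation}
Equality holds only if, after an orthogonal change of variables, each $v_i$ is a multiple of $Y_i$. Moreover, \eqref{three} holds.
\end{teo}

\begin{proof}
Since $tX^2+8(X-1)^2\ge h(t)$ for all $X\in\R$ and $t>-8$, inequality \eqref{three} follows from \eqref{gaussineq}. For $\lb\in\K$ we set
$$t_i=\lb_i-\frac32,\qquad\xi_i=h(t_i),\qquad s=\frac13\sum_i\xi_i,\qquad y=\xi-s\one.$$
We have to show that $s\ge0$ on $\K$. We know that $t_i\ge-\frac32$ and, by Theorem \ref{fh}, that $t_i+t_j\ge-1$ for $i\ne j$. As $h$ is concave and increasing,
$$\xi_i+\xi_j\ge h(-\tfrac32)+h(\tfrac12)=-\tfrac{304}{221}>-\tfrac{40}{29}=-h(\tfrac53).$$
Hence the set $\K_-=\K\cap\{s\le0\}$, which contains $P$, is compact, and
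\begin{equation}\label{range}
-\tfrac32\le t_i\le\tfrac53\qquad\hbox{on }\K_-.
\end{equation}

\emph{Step 1. If $y=0$, then $s\ge0$.} The function $s+n|y|^2$ attains its minimum over $\K$ at some $\lb^n\in\K_-$, and $y(\lb^n)\to0$ as $n\to\infty$. These points are exposed by Remark \ref{touch}, so $\lb^n\to P$ by Lemma \ref{compact}. If $\lb\in\K$ and $y(\lb)=0$, then $s(\lb)\ge s(\lb^n)\to0$.

\emph{Step 2. For every $c>0$ there is $n$ such that $F_n=s+c|y|+n|y|^2\ge0$ on $\K$.} Otherwise each $F_n$ has a negative minimum at some $\lb^n\in\K_-$. By Step 1, $y(\lb^n)\ne0$, so $\lb^n$ is exposed. Since $y(\lb^n)\to0$, Lemma \ref{compact} gives $\lb^n\to P$ and $m^n\to\frac13\one$. At $\lb^n$, the vector
$$\nabla_\xi F_n=\frac13\one+(c+2n|y|)\frac y{|y|}$$
has components with sum one, and they are proportional to $m_i^n/h'(t_i^n)$. So it converges to $\frac13\one$. But its distance from $\frac13\one$ is at least $c$.

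\emph{Step 3. Let $c\ge0$ be such that $F=s+c|y|\ge0$ on $\K$. Then $F>0$ wherever $y\ne0$.} Suppose that $F(\lb)=0$ and $y(\lb)\ne0$. Then $\lb\in\K_-$ is exposed, with weights $m_i>0$ proportional to $h'(t_i)\,\partial F/\partial\xi_i$. By homogeneity $\xi\cdot\nabla_\xi F=F=0$, and $h(t)/h'(t)=t+t^2/8$. Therefore
$$\sum_im_it_i^2=8I,\qquad\hbox{where }I=-\sum_im_it_i=\frac32-\bar\lb.$$
In particular $I>0$. By \eqref{range}, $t_i^2-\frac16t_i\le\frac52$. Averaging with the weights $m_i$, we get $I\le\frac{15}{49}<\frac13$. Thus $\bar\lb>7/6$ and
$$\sigma^2=8I-I^2>\frac{23}3\,I>\frac{152}{21}\,I,$$
which contradicts \eqref{key2}.

\emph{Step 4. Conclusion.} Suppose that $s<0$ somewhere on $\K$. By Step 1, the supremum $c$ of $-s/|y|$ over $\K_-\cap\{y\ne0\}$ is positive. By Step 2, a maximizing sequence stays away from $\{y=0\}$, so $c$ is attained. This contradicts Step 3, and \eqref{gaussineq} is proved.

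If equality holds for $v$, then $\lb=(\Ray(v_i))_i$ minimizes $s$ and is exposed. Step 3 with $c=0$ gives $\lb=P$, so $\sigma=0$. The form of $v$ follows from Proposition \ref{plane}, \eqref{key1} and Lemma \ref{hom}.
\end{proof}

\section{Optimal three-partitions of the ball}

With $N=d+3$ and $\beta$ as in \eqref{beta}, we set
$$\eps_d=\Big(\frac18-\beta\Big)\Big(\frac2N+\frac N{j_\nu^2}\Big)^{-1}>0.$$

\begin{teo}\label{main}
Let $d\ge2$, and let $p\in(0,\infty]$ satisfy $p\ge1-\eps_d$. Then the minimum in \eqref{pb} equals $j_\nu^2$, where $\nu=(d+1)/2$. Up to an orthogonal map and sets of zero capacity, the Y-partition is the only solution. If $d\ge70$, then $\eps_d\ge1$, so that every $p\in(0,\infty]$ is allowed.
\end{teo}

\begin{proof}
Let $\Om_1,\Om_2,\Om_3$ be a competitor and $y_i=\lb_1(\Om_i)/j_\nu^2-1>-1$. Let $u_i\in H^1_0(B)$ be a non-negative first eigenfunction of $j_\nu\Om_i$, and put
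$$v_i=\T u_i,\qquad X_i=\|v_i\|,\qquad Z_i=\sqrt\theta\,\|u_i\|_{L^2(B)}.$$
The triple $v$ is admissible, and the numbers $Z_i>0$ can be chosen freely. Lemma \ref{trans} and \eqref{three} give
\begin{equation}\label{chain}
\begin{aligned}
\frac1\theta\sum_iy_iZ_i^2&\ge\sum_i\Big(\Ray(v_i)-\frac32\Big)X_i^2+\frac1\beta\sum_i(X_i-Z_i)^2\\
&\ge-8\sum_i(X_i-1)^2+\frac1\beta\sum_i(X_i-Z_i)^2.
\end{aligned}
\end{equation}

\emph{The case $p\ge1$.} Take $Z_i=1$. Since $1/\beta>8$, we get $\sum_iy_i\ge0$, which is the inequality for $p=1$. Suppose that equality holds. Then $X_i=1$ for each $i$, and $\sum_i(\Ray(v_i)-\frac32)\le0$. As $h(t)\le t$, we have equality in \eqref{gaussineq}. So, after an orthogonal change of variables, the $u_i$ are the first eigenfunctions of the Y-partition of $B$. Hence each $\Om_i$ contains the corresponding wedge, up to a set of zero capacity. Being open and disjoint from the other two cells, it is also contained in that wedge. The statement for $p>1$ follows from the monotonicity of the $p$-means.

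\emph{The case $p<1$.} Let $1/C=1/8-\beta$. The Cauchy--Schwarz inequality gives
$$8(X_i-1)^2\le\frac1\beta(X_i-Z_i)^2+C(Z_i-1)^2.$$
Setting $\eps=1/(C\theta)\ge\eps_d$, we deduce from \eqref{chain} that
$$\sum_i\big(\eps y_iZ_i^2+(Z_i-1)^2\big)\ge0\qquad\hbox{for all }Z_1,Z_2,Z_3>0.$$
The same then holds for every smaller $\eps>0$, and we take $\eps=1-p\in(0,1)$. Choosing $Z_i=1/(1+\eps y_i)$, we find $\sum_iy_i/(1+\eps y_i)\ge0$. By Bernoulli's inequality,
$$(1+y_i)^p=\frac{1+y_i}{(1+y_i)^\eps}\ge\frac{1+y_i}{1+\eps y_i}=1+\frac{p\,y_i}{1+\eps y_i},$$
with equality only if $y_i=0$. Thus $\sum_i(1+y_i)^p\ge3$, and equality brings us back to the equality case for $p=1$.

\emph{Large dimensions.} Lorch's inequality $j_\nu^2>(\nu+1)(\nu+5)=N(N+8)/4$, proved in \cite{Lo}, gives
$$\beta+\frac2N+\frac N{j_\nu^2}<\frac{4(N+2)}{(N+8)^2}+\frac2N+\frac4{N+8}.$$
The right-hand side decreases for $N\ge5$ and is less than $0.123$ for $N=73$. Hence $\eps_d>1$ for $d\ge70$.
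\end{proof}

\section{Appendix: Proof of the Transplantation Lemma}

We write $j=j_\nu$ and $j_k=j_{\nu,k}$, and a prime denotes $d/dt$. On $(0,1)$ we consider
$$a=\rho\,\frac{dt}{d\rho}=c_1J_\nu(\rho)^2,\qquad b=r\,\frac{dt}{dr}=c_2r^{2\nu}e^{-r^2/2},\qquad g(t)=\int_0^t(2\nu-\theta\rho^2)\,dt,$$
where $\theta>0$ is chosen so that $g(1)=0$. The three functions vanish at both endpoints and are positive inside, $g$ being strictly concave. By the product formula for $J_\nu$,
\begin{equation}\label{ode}
a'=2\nu-2\varphi,\qquad b'=2\nu-r^2,\qquad\hbox{where }\ \varphi=\sum_k\frac{2\rho^2}{j_k^2-\rho^2}.
\end{equation}
By \eqref{ray}, $\varphi/\rho^2$ is strictly increasing, with initial value $1/N$.

\begin{lemma}\label{app1}
We have $a\,(1-\rho^2/j^2)\le g\le a$ and $\frac2N\le\theta\le\frac2N+\frac N{j^2}$.
\end{lemma}

\begin{proof}
From \eqref{ode} we get
$$(a-g)'=\rho^2\Big[\theta-\frac{2\varphi}{\rho^2}\Big],\qquad\Big(g-a\Big(1-\frac{\rho^2}{j^2}\Big)\Big)'=\frac{\rho^2}{j^2}\Big[N-\theta j^2+4\sum_k\frac{j^2-\rho^2}{j_k^2-\rho^2}\Big].$$
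Both brackets are decreasing, and both differentiated functions vanish at $t=0$ and $t=1$. So these functions are non-negative, and the brackets are non-negative at $\rho=0$. By \eqref{ray}, the latter fact gives the bounds on $\theta$.
\end{proof}

\begin{lemma}\label{app2}
We have $b\le a$ and $(b-g)^2\le\beta\sqrt\theta\,\rho\,r\,(a^2-b^2)$.
\end{lemma}

\begin{proof}
Let $\mathcal E[f]=ff''+2(2\nu-f')$. By \eqref{ode}, $\mathcal E[b]=0$. Suppose that $f$ is positive, vanishes at the endpoints and satisfies $\mathcal E[f]\le0$. Then $b\le f$. Indeed, at a positive maximum of $b-f$ we would have $2\nu-f'=r^2$, and so
$$f''\le-\frac{2r^2}f<-\frac{2r^2}b=b'',$$
which is impossible. In the same way, $\mathcal E[f]\ge0$ implies $f\le b$. Since $\mathcal E[g]=2\theta\rho^2(1-g/a)\ge0$, we have $g\le b$.

For the upper barrier we set
$$\mu=\frac{N(N+2)}{j^2},\qquad T=\frac{\theta N}2,\qquad K=\mu\sqrt T,\qquad f=\frac{Ka+g}{K+1}.$$
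Here $\mu\ge1$ by \eqref{ray}, and $T\ge1$ by Lemma \ref{app1}. It follows that
\begin{equation}\label{K}
K(K+1)-\mu(K+T)=K(\mu-1)(\sqrt T-1)\ge0.
\end{equation}
Let $\Sigma_0=\sum_k(j_k^2-\rho^2)^{-2}$ and $\Sigma_1=\sum_kj_k^2(j_k^2-\rho^2)^{-2}$. Then $\rho\,\partial_\rho\varphi=4\rho^2\Sigma_1=2\varphi+4\rho^4\Sigma_0$. Lemma \ref{app1} gives $f/a\ge1-\rho^2/((K+1)j^2)$, and hence
\begin{align*}
\frac{K+1}2\,\mathcal E[f]&=2K\varphi+\theta\rho^2-\frac fa\big(K\rho\,\partial_\rho\varphi+\theta\rho^2\big)\\
&\le\frac{4\rho^4\Sigma_0}{K+1}\Big[\frac{K\Sigma_1}{j^2\Sigma_0}+\frac\theta{4j^2\Sigma_0}-K(K+1)\Big].
\end{align*}
The sum $\Sigma_0$ increases with $\rho$. The quotient $\Sigma_1/\Sigma_0$ is the mean of $j_k^2$ with the weights $j_k^{-4}(1-\rho^2/j_k^2)^{-2}$. As the last factor decreases with $k$, this mean is largest at $\rho=0$, by Chebyshev's sum inequality. Using \eqref{ray}, we see that the bracket is at most $\mu(K+T)-K(K+1)$. By \eqref{K}, $\mathcal E[f]\le0$, and so $g\le b\le f\le a$. Consequently
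$$(b-g)^2\le\frac{K^2(a-g)^2}{(K+1)^2},\qquad a^2-b^2\ge a^2-f^2\ge\frac{2Ka(a-g)}{(K+1)^2},$$
and Lemma \ref{app1} yields
\begin{equation}\label{almost}
(b-g)^2\le\frac{K\rho^2}{2j^2}\,(a^2-b^2).
\end{equation}

It remains to compare $\rho$ and $r$. Since $(\log(\rho/r))'=1/a-1/b\le0$, the quotient $\rho/r$ is nonincreasing. If $2\rho^2>Nr^2$ at some $t_0$, the same holds on $(0,t_0)$. There $(a-b)'=r^2-2\varphi\le r^2-2\rho^2/N<0$, against $b\le a$. So
$$\rho\le\sqrt{\frac N2}\;r=\frac{N\sqrt\theta}{2\sqrt T}\;r.$$
We insert this in \eqref{almost} and note that $\mu N/(4j^2)=\beta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{trans}]
Let first $u\in C_c^\infty(B\setminus\{0\})$, and let $\Lambda=\frac32(d-\frac12)$. The radial factors in \eqref{defT} solve, respectively,
$$-\Delta R+\Lambda|x|^{-2}R=R,\qquad-LR+\Lambda|x|^{-2}R=\tfrac32R.$$
Factoring them out and integrating by parts, we obtain, with double integrals over $(0,1)\times\partial B_1$,
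\begin{align*}
\int_B\big(|\nabla u|^2-u^2\big)\,dx&=\iint\big(a^2|\partial_tw|^2+|\nabla_\omega w|^2-\Lambda w^2\big),\\
\|\nabla\T u\|^2-\tfrac32\|\T u\|^2&=\iint\big(b^2|\partial_tw|^2+|\nabla_\omega w|^2-\Lambda w^2\big).
\end{align*}
The difference of the two lines is $\mathcal D=\iint(a^2-b^2)|\partial_tw|^2$. The numbers $X=\|\T u\|$ and $Z=\sqrt\theta\,\|u\|_{L^2(B)}$ satisfy $X^2=\iint r^2w^2$ and $Z^2=\iint\theta\rho^2w^2$. Since $r^2-\theta\rho^2=(g-b)'$, Lemma \ref{app2} gives
\begin{align*}
|X^2-Z^2|=2\Big|\iint(b-g)\,w\,\partial_tw\Big|&\le2\Big(\iint\sqrt\theta\,\rho\,r\,w^2\Big)^{1/2}\sqrt{\beta\mathcal D}\\
&\le2\sqrt{XZ}\sqrt{\beta\mathcal D}\le(X+Z)\sqrt{\beta\mathcal D}.
\end{align*}
Thus $(X-Z)^2\le\beta\mathcal D$, which is \eqref{transineq}. As $1/\beta>3/2$, this inequality bounds the $H^1(\gamma)$ norm of $\T u$ by a multiple of the $H^1$ norm of $u$. Since $d\ge2$, the space $C_c^\infty(B\setminus\{0\})$ is dense in $H^1_0(B)$, and the general case follows.
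\end{proof}

\end{document}
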